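# Groupoid actions on fields of Kirchberg algebras and equivariant Dadarlat–Pennig theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We first classify amenable, isometrically shift-absorbing actions of locally compact groupoids on continuous fields of Kirchberg algebras by equivariant KK-theory, and compute the homotopy groups of their automorphism groups. We then turn to étale groupoids, for which isometric shift-absorption is equivalent to outerness of the isotropy. For an amenable étale groupoid with torsion-free isotropy, outer actions on locally trivial bundles of stable Kirchberg algebras correspond bijectively to bundles over the classifying space. This extends Izumi's conjecture and the Dadarlat–Pennig classification to groupoids.

## Introduction

The Kirchberg–Phillips theorem [Ki, Ph] has been extended in two directions. Continuous fields of Kirchberg algebras are classified by the theorem of Kirchberg and Gabe [Ki, Ga2]. Amenable, isometrically shift-absorbing actions of locally compact groups on Kirchberg algebras are classified by the theorem of Gabe and Szabó [GS].

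Both subjects have a homotopy-theoretic side. Dadarlat [D1] computed the homotopy groups of the automorphism group of a Kirchberg algebra. For strongly self-absorbing $D$, Dadarlat and Pennig [DP] classified bundles with fibre $D\otimes\mathbb K$ by the first group of a cohomology theory $E_D^*$. Izumi [Iz] conjectured that outer actions of a torsion-free amenable group on a stable Kirchberg algebra are classified by bundles over the classifying space. This follows from [Me2] and [GS].

Evans and Pennig [EP] began an equivariant Dadarlat–Pennig theory. Kamikawa [Ka] developed it for compact groups and obtained an equivariant version of Dadarlat's computation. In both papers the group acts trivially on the base. In the motivating examples from twisted K-theory it does not, and over the leaf space of a foliation there may be no acting group at all. The natural setting is an action of a groupoid $\mathcal G$, and the natural invariant is Le Gall's $KK^{\mathcal G}$ [LG].

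The closest results in this direction are the classification of equivariantly $\mathcal O_2$-stable group actions on non-simple algebras by Pagliero and Szabó [PS], and Szabó's general KK-uniqueness theorem for group actions [Sz2]. The extension picture of $KK^{\mathcal G}$ is studied in [BF]. For von Neumann algebras, free actions of amenable discrete measured groupoids on fields of hyperfinite $\mathrm{II}_1$ factors are classified in [PSV]. We know of no earlier C\*-algebraic classification for general groupoids.

In the first half of the paper we prove such a classification. Let $\mathcal G$ be a second countable, locally compact Hausdorff groupoid with a Haar system and unit space $X$. A *Kirchberg field* is a separable, $\mathcal O_\infty$-stable, continuous $C_0(X)$-algebra whose fibres are Kirchberg algebras. Here $\mathcal O_\infty$-stability is automatic if the field is locally trivial or $X$ is finite-dimensional [TW, HRW]. We call a Kirchberg field with a $\mathcal G$-action *admissible* if the action is amenable and isometrically shift-absorbing (Definition 1.4).

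**Theorem A.** *Let $A$ and $B$ be admissible. Every invertible $\kappa\in KK^{\mathcal G}(A,B)$ is the class of an equivariant imprimitivity bimodule. It is the class of a cocycle conjugacy if $A$ and $B$ are stable, or if they are unital and $\kappa$ maps $[1_A]_0$ to $[1_B]_0$.*

When $X$ is a point this is the Gabe–Szabó theorem, and when $\mathcal G=X$ it is Kirchberg's theorem for fields. Write $A_{\mathcal G}=\mathbb K(L^2(\mathcal G)\otimes\ell^2)\otimes_XA$. The next result extends the stable case of [D1, Ka] to non-compact groups and to groupoids.

**Theorem B.** *Let $A$ be admissible and let $Y$ be a compact metrizable space. Then $[Y,\mathrm{Aut}_{\mathcal G}(A_{\mathcal G})]$ is the group of units of the ring $KK^{\mathcal G}(A,C(Y,A))$. For $n\ge1$,*
$$\pi_n(\mathrm{Aut}_{\mathcal G}(A_{\mathcal G}))\cong KK^{\mathcal G}(A,S^nA).$$

In the second half $\mathcal G$ is étale. An action is *outer* if every isotropy arrow other than a unit acts on its fibre by an outer automorphism.

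**Theorem C.** *An action of an étale groupoid on a Kirchberg field is isometrically shift-absorbing if and only if it is outer.*

Thus Theorem A classifies all outer actions of an amenable étale groupoid on Kirchberg fields. Without torsion, the invariant becomes topological.

**Theorem D.** *Let $\mathcal G$ be amenable and étale with torsion-free isotropy groups, and let $\mathsf A$ be a stable Kirchberg algebra. The Borel construction is a bijection*
$$\{\text{outer actions on locally trivial }\mathsf A\text{-bundles over }X\}/\text{cocycle conjugacy}\;\longrightarrow\;[B\mathcal G,B\mathrm{Aut}(\mathsf A)].$$
*In particular, for a strongly self-absorbing Kirchberg algebra $D$, the outer actions with fibre $D\otimes\mathbb K$ are classified by $E^1_D(B\mathcal G)$.*

Our proof of Theorem A does not use a stable uniqueness theorem. Its main step is an $\mathcal O_2$-embedding theorem for groupoids, which we derive from a comparison result with uniform control of ranges (Proposition 2.1). Several ingredients adapt earlier ideas:

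- the averaging argument of [GS];
- stabilization by the regular representation [MP, Me1];
- scaling elements [BC];
- the reindexing and existence arguments of [Ga1, Ga2];
- Phillips' passage from homotopy to asymptotic unitary equivalence [Ph].

The proof of Theorem D follows Meyer's strategy for groups [Me2].

Section 1 sets up correspondences and the two conditions on actions. Section 2 contains the embedding, existence and uniqueness theorems, and the proofs of Theorems A and B. Section 3 proves Theorems C and D.

## 1 Preliminaries

### 1.1 Groupoid actions and equivariant KK-theory

**Notation 1.1.** The range and source maps are $r$ and $s$, and the Haar system is $(\lambda^x)$. A $\mathcal G$-algebra is a separable $C_0(X)$-algebra with a continuous action. Hilbert modules are countably generated, and all homomorphisms and representations are $C_0(X)$-linear. We write $\mathcal L$ and $\mathbb K$ for adjointable and compact operators, and $H^\infty=\ell^2\otimes H$.

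For an element or operator $T$ and $g\in\mathcal G$, let $g(T)$ be the image of $T_{s(g)}$ in the fibre over $r(g)$. In a formula containing $g$, all other terms are evaluated at $r(g)$. Put
$$\partial T(g)=g(T)-T,\qquad \|\partial T\|_K=\sup_{g\in K}\|\partial T(g)\|.$$
We call $T$ *invariant* if $\partial T=0$. The letter $K$ always denotes a compact subset of $\mathcal G$.

Every $\mathcal G$-algebra $J$ has a *good* approximate unit $(e_n)$. This means that it is increasing, quasicentral for a given separable set of multipliers, and satisfies $\|\partial e_n\|_K\to0$ for all $K$. Indeed, for any approximate unit and $\chi\in C_c(\mathcal G)$, the elements $\chi\,\partial e_n$ tend weakly to $0$ in $r^*J$, so the usual convexity argument applies.

A *correspondence* from $A$ to $B$ is a $\mathcal G$-Hilbert $B$-module with a nondegenerate equivariant representation of $A$. It is *proper* if $A$ acts by compact operators, and *full* if all its fibres are nonzero. A *cocycle conjugacy* is an isomorphism $\varphi\colon A\to B$ together with a unitary cocycle $u\in\mathcal M(r^*B)$ such that $\varphi(g(a))=u_g\,g(\varphi(a))u_g^*$. Equivalently, it is an equivariant imprimitivity bimodule whose underlying right Hilbert module is $B$.

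A *cycle* for $KK^{\mathcal G}(A,B)$ is an operator $T\colon H^0\to H^1$ between modules with equivariant representations of $A$, such that
$$Ta-aT,\qquad (T^*T-1)a,\qquad (TT^*-1)a,\qquad \chi\,\partial T\,a$$
are compact for $a\in A$ and $\chi\in C_c(\mathcal G)$. We use the following standard facts [LG].

- The class $[T]$ does not change if we add an operator $T'$ with $T'A$ compact.
- We have $[T'T]=[T']+[T]$, and an invariant unitary intertwiner has class $0$.
- A proper correspondence $H$ defines the cycle $H\to0$. Tensor products of these correspond to Kasparov products.
- Cycles and homotopies may be replaced by ones on the essential submodules $\overline{AH^i}$, by taking the product with $1_A$.

We also use Cuntz's theorem [Cu]: full properly infinite projections with the same $K_0$-class are equivalent.

Two formulas will recur. A contraction $T\colon H\to H'$ has the unitary dilation
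$$U(T)=\begin{pmatrix}T&(1-TT^*)^{1/2}\\-(1-T^*T)^{1/2}&T^*\end{pmatrix}\colon H\oplus H'\to H'\oplus H.$$
In a C\*-category with direct sums, an isometry $V\colon L\to M$ and a unitary $\sigma\colon H\oplus L\to L$ give a unitary
$$W(V,\sigma)=V\sigma(1\oplus V^*)+(1-VV^*)\,\mathrm{pr}_M\colon H\oplus M\to M.$$

### 1.2 Stabilization

Let $\mathcal H=L^2(\mathcal G)\otimes\ell^2$. For a $\mathcal G$-Hilbert module $H$ put $H^\sharp=\mathcal H\otimes_XH$. This is the completion of the compactly supported sections of $r^*H^\infty$. The module $A^\sharp$ is an equivariant imprimitivity bimodule between $A_{\mathcal G}=\mathbb K(A^\sharp)$ and $A$. Hence the correspondences from $A_{\mathcal G}$ to $B$ are exactly the modules $H^\sharp$, where $H$ is a correspondence from $A$ to $B$. We identify the KK-groups of $A$ and $A_{\mathcal G}$.

For any $T\in\mathcal L(H,E)$, the formula $(T^\sharp\xi)(h)=h(T)\xi(h)$ defines an invariant operator $H^\sharp\to E^\sharp$. The map $T\mapsto T^\sharp$ is a $*$-functor, and it is strictly continuous on bounded sets.

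**Lemma 1.2** (cf. [MP, Me1]). *Let $H,E$ be correspondences from $A$ to $B$, and let $b\in A_{\mathcal G}$.*

1. *If $(T_i)$ is a bounded net with $\|\partial T_i\|_K\to0$ for all $K$, then $(T_i^\sharp-1\otimes T_i)b\to0$ and $b(T_i^\sharp-1\otimes T_i)\to0$.*
2. *If $Ta-aT$ and $\chi\,\partial T\,a$ are compact for all $a$ and $\chi$, then $(T^\sharp-1\otimes T)b$ and $b(T^\sharp-1\otimes T)$ are compact.*
3. *If $\overline{\langle H,H\rangle}=B$, then $H^\sharp\cong B^\sharp$ as $\mathcal G$-Hilbert modules.*

*Proof.* It suffices to treat $b=|\zeta\rangle\langle\zeta'|\otimes a$ with $\zeta\in\mathcal H$ compactly supported. Then $(T^\sharp-1\otimes T)b$ is $\langle\zeta'|\otimes1$ followed by the operator $H\to E^\sharp$ given by the section $h\mapsto\zeta(h)\otimes\partial T(h)a$. Its norm is at most $\|\partial T\|_{\operatorname{supp}\zeta}\|\zeta\|\|\zeta'\|\|a\|$. In case (2) this section is approximated by finite sums $\sum\zeta_j\otimes k_j$ with $k_j$ compact. Applying the same argument to $T^*$ proves (1) and (2).

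For (3), there is a non-equivariant unitary $w\colon H^\infty\to B^\infty$ [MP, Theorem 1.9]. Multiplication by $h\mapsto h(w)$ is the required invariant unitary. ∎

A non-equivariant correspondence $\Phi$ induces an equivariant one, $\operatorname{Ind}\Phi$. It is the completion of the compactly supported sections of $s^*\Phi$, with
$$\langle\xi,\eta\rangle_x=\int h\big(\langle\xi(h),\eta(h)\rangle\big)\,d\lambda^x(h),\qquad (a\xi b)(h)=h^{-1}(a)\xi(h)h^{-1}(b),\qquad (g\xi)(h)=\xi(g^{-1}h).$$
It is full if $\Phi$ is.

### 1.3 Isometrically shift-absorbing actions

**Definition 1.3.** Let $H,E$ be correspondences from $A$ to $B$, let $H'$ be a $\mathcal G$-Hilbert $B$-module, and let $F\subset A$ be finite. We say that $c\in\mathbb K(H',E)$ *imitates* $k\in\mathbb K(H',H)$ within $(F,K,\varepsilon)$ if
$$\|c^*a\,g(c)-k^*a\,g(k)\|\le\varepsilon\qquad(a\in F\cup\{1\},\ g\in K\cup X).$$
We write $H\prec E$ if every contraction $k$ can be imitated arbitrarily well by contractions.

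It suffices to check this for finite families of vectors from a total subset of $H$. Indeed, one replaces $\sum|\xi_i\rangle\langle\zeta_i|$ by $\sum|\eta_i\rangle\langle\zeta_i|$ and rescales.

Suppose that $H'=H$ and that $c,k$ are contractions. Expanding $|ac-ca|^2$ and $|\partial c|^2$ shows that a sufficiently good imitation satisfies
$$\|c^*c-k^*k\|\le\varepsilon,\qquad\|ac-ca\|\le\|ak-ka\|+\varepsilon\quad(a\in F),\qquad\|\partial c\|_K\le\|\partial k\|_K+\varepsilon.\tag{1.1}$$
The accuracy needed does not depend on $k$.

**Definition 1.4.** Regard $A$ and $A^\sharp$ as correspondences from $A$ to $A$. The action is *amenable* if $A\prec A^\sharp$, and *isometrically shift-absorbing* if $A^\sharp\prec A$.

For a group acting on a Kirchberg algebra, these two conditions follow from the hypotheses of [GS]: use the quasicentral approximation property and [GS, Proposition 3.8]. If $\mathcal G$ is amenable, there are $\zeta_n\in\mathcal H$ with $\|\zeta_n\|\le1$ and $\langle\zeta_n,g\zeta_n\rangle\to1$ locally uniformly [AR]. The vectors $\zeta_n\otimes a$ then show that every action is amenable.

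Each condition passes from $A$ to $A\otimes_XA'$ when $A'$ is a nuclear $\mathcal G$-algebra. Each also passes to $C(Y,A)$, with the action of $\mathcal G\times Y$, when $Y$ is compact and metrizable.

**Example 1.5.** Let $\mathcal O_{\mathcal G}$ be the Toeplitz–Pimsner algebra of $\mathcal H$. Since $\mathcal H\cong C_0(X)^\infty$ as a Hilbert module, this is a quasi-free action on $C_0(X)\otimes\mathcal O_\infty$. Its infinite tensor power over $X$ is isometrically shift-absorbing, as one sees from the creation operators in a distant factor. So every amenable action on a Kirchberg field becomes admissible after tensoring with this model.

**Lemma 1.6.** *Suppose $B^\sharp\prec B$, and let $E$ be a $\mathcal G$-Hilbert $B$-module. Every contraction in $\mathbb K(H',E^\sharp)$ can be imitated arbitrarily well by contractions in $\mathbb K(H',E)$, even with $F$ a finite subset of $\mathcal L(E)$.*

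*Proof.* We have $E^\sharp=E\otimes_BB^\sharp$, and
$$\langle\xi\otimes m,Tg(\xi'\otimes m')\rangle=\big\langle m,\langle\xi,Tg\xi'\rangle\,gm'\big\rangle.$$
On $K$, the section $g\mapsto\langle\xi,Tg\xi'\rangle$ is uniformly approximated by finite sums $\sum\chi_j(g)b_j$ with $b_j\in B$. So we may replace $\xi_i\otimes m_i$ by $\xi_in_i$, where the $n_i\in B$ imitate the $m_i$. ∎

We need two non-equivariant facts.

**Lemma 1.7.** *Let $A,B$ be Kirchberg fields, and forget the actions.*

1. *There is a full proper correspondence $\Phi$ from $A$ to $B$.*
2. *If $E$ is full, then $H\prec E^\infty$ for every correspondence $H$.*

*Proof.* (1) Separable, nuclear, stable, $\mathcal O_2$-stable algebras are classified by their primitive ideal spaces, and every homeomorphism lifts [Ga1, Theorem 6.13]. So we have maps over $X$
$$A\to A\otimes\mathcal O_2\otimes\mathbb K\cong B\otimes\mathcal O_2\otimes\mathbb K\to B\otimes\mathcal O_\infty\otimes\mathbb K\cong B\otimes\mathbb K.$$
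Their composite is fibrewise injective. Take its essential submodule.

(2) The maps $a\mapsto(\langle\eta_i,a\eta_j\rangle)\in M_n(B)$ with $\eta_i\in E^\infty$ form an operator convex cone. As $A$ is separable and nuclear, [KR2, Proposition 4.2] says that a completely positive map $\rho$ lies in its point-norm closure if, for each $a\ge0$, $\rho(a)$ lies in the ideal generated by the values of the cone at $a$. The fibres are simple, so this ideal consists of the sections vanishing wherever $a$ vanishes. Hence the criterion holds for $\rho(a)=(\langle\xi_i,a\xi_j\rangle)$ with $\xi_i\in H$. To include $a=1$, factor $\xi_i=u\xi_i'$ with $u\in A$. ∎

## 2 Gabe–Szabó type theorems for groupoids

### 2.1 Comparison and the $\mathcal O_2$-embedding theorem

In this subsection $A$ and $B$ are Kirchberg fields, the action on $A$ is amenable, and the action on $B$ is isometrically shift-absorbing. The point of the following proposition is that $f$ does not depend on $k$.

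**Proposition 2.1** (cf. [GS, Lemma 3.16]). *Let $H,E$ be correspondences from $A$ to $B$, with $E$ full. Given a contraction $u\in A$ and $(F,K,\varepsilon)$, there is a positive contraction $f\in\mathbb K(E)$ with the following property. For every contraction $k\in\mathbb K(H)$, there is a contraction $c\in\mathbb K(H,E)$ which imitates $uk$ within $(F,K,\varepsilon)$ and satisfies $\|(1-f)c\|\le\varepsilon$.*

*Proof.* We may assume that $F$ consists of contractions. It suffices to obtain errors bounded by a fixed multiple of $\varepsilon$.

*Step 1: choice of $f$.* By amenability, $u$ is imitated within $(F,K,\varepsilon)$ by a vector $Z\in A^\sharp$ with $\|Z\|\le1$ and support in a compact set $C\subset\mathcal G$. Regard $Z$ as an operator $H\to H^\sharp$. Then $Zk$ imitates $uk$ for every contraction $k$. Choose a positive contraction $v\in A$ with $\|v^\sharp Z-Z\|\le\varepsilon$.

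Write $a^h=h^{-1}(a)$. By compactness of $C$ there is a finite set $F'\subset A$ such that each $a^h$, for $a\in F$ and $h\in C$, is within $\varepsilon$ of $a'_{s(h)}$ for some $a'\in F'$.

Let $\Phi$ be as in Lemma 1.7(1). Since $v$ acts compactly on $\Phi$, Lemma 1.7(2) gives a contraction $d\in\mathbb K(\Phi,E^\infty)$ with $\|d^*a'd-va'v\|\le\varepsilon$ for $a'\in F'\cup\{1\}$. Hence, in the fibre over $s(h)$,
$$\|d^*a^hd-va^hv\|\le3\varepsilon\qquad(a\in F\cup\{1\},\ h\in C).\tag{2.1}$$
The map $h\mapsto h(dd^*)$ is a continuous section of compact operators over $C$. So we can choose $f$ from an approximate unit of $\mathbb K(E)$, acting diagonally, such that
$$\|(1-f)\,h(dd^*)\,(1-f)\|\le\varepsilon^2\qquad(h\in C).\tag{2.2}$$

*Step 2: averaging.* By Lemma 1.7(2) there are contractions $S_n\colon H\to\Phi^\infty$ with $S_n^*aS_n\to a$ strictly for all $a\in A$. Put $T_n=(1\otimes d)S_n$. Given $k$, put $k_n=T_n^\sharp Zk$. After absorbing the copies of $\ell^2$, this is a contraction in $\mathbb K(H,E^\sharp)$. By (2.2), $\|(1-f)k_n\|\le\varepsilon$.

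Since $T_n^\sharp$ is invariant,
$$k_n^*a\,g(k_n)=(Zk)^*\,(T_n^{\sharp*}aT_n^\sharp)\,g(Zk).$$
The middle operator is multiplication by $h\mapsto h(T_n^*a^hT_n)$, and only $h\in C$ contributes. By (2.1), on $C$ it is within $3\varepsilon$ of multiplication by $h\mapsto h(S_n^*va^hvS_n)$. The latter operators converge strictly to $v^\sharp av^\sharp$, and $Zk$ is compact. Thus for large $n$, $k_n$ imitates $v^\sharp Zk$ within $(F,K,4\varepsilon)$. It therefore imitates $uk$ within $(F,K,7\varepsilon)$.

*Step 3.* By Lemma 1.6, choose a contraction $c\in\mathbb K(H,E)$ imitating $k_n$ within $(F\cup\{(1-f)^2\},K,\min(\varepsilon,\varepsilon^2))$. Then $c$ imitates $uk$ and $\|(1-f)c\|\le2\varepsilon$. ∎

Choosing $u$ with $uk$ close to $k$, we obtain the following.

**Corollary 2.2.** *If $E$ is full, then for every contraction $k\in\mathbb K(H)$ and every $(F,K,\varepsilon)$ there is a contraction $c\in\mathbb K(H,E)$ satisfying (1.1).*

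**Theorem 2.3** (cf. [GS, Theorem 4.8], [PS]). *There is a full proper correspondence from $A$ to $B$ on which a unital copy of $\mathcal O_2$ acts by invariant operators commuting with $A$.*

*Proof.* It suffices to find one full proper correspondence. We can then apply this to $A\otimes\mathcal O_2$ and restrict to $A$.

Fix a full correspondence $H$, for instance $\operatorname{Ind}\Phi$. Consider the bounded sequences $(T_n)$ in $\mathbb K(H)$ with $[T_n,a]\to0$ and $\|\partial T_n\|_K\to0$ for all $a$ and $K$. Let $\mathcal D$ be the quotient of this C\*-algebra by the ideal of sequences with $T_na\to0$ for all $a$.

Call $e\in\mathcal D$ *exhausting* if it is represented by positive contractions tending strictly to $1$. Subsequences of a good approximate unit show that each $T\in\mathcal D$ satisfies $eT=T$ for some exhausting $e$.

**Claim.** *If $e$ is exhausting and $T\in\mathcal D$ is a contraction, there are $c_1,c_2\in\mathcal D$ with $ec_i=c_i$ and $c_i^*c_j=\delta_{ij}T^*T$.*

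Let $(u_m)$ be a good approximate unit of $A$. Apply Proposition 2.1 to the correspondences $H\oplus H$ and $H$, the element $u_m$, and triples $(F_m,K_m,\varepsilon_m)$ of increasing accuracy. This gives operators $f_m$. Choose $m(n)\to\infty$ so slowly that $\|(1-e_n)f_{m(n)}\|\to0$. Now imitate $u_{m(n)}(T_n\o\!\oplus T_n)$, where the $T_n$ are contractions representing $T$. The sequence $(u_{m(n)}T_n)$ also represents $T$. So (1.1) shows that the two components of the imitating operators define elements $c_1,c_2\in\mathcal D$ with the required properties. This proves the claim.

*A large projection.* Call a projection $p\in\mathcal D$ *large* if there is $c\in\mathcal D$ such that $pc=c$ and $c^*c$ is exhausting. Apply the claim to $e=c^*c$ and an arbitrary projection $T=p'$. The partial isometries $cc_1,cc_2$ show that $p'\oplus p'\precsim p$.

To construct a large projection, take exhausting $e,e'$ with $e'e=e$, and apply the claim to $e$ and $T=e'$. Since $e'c_i=c_i$, the element $v=c_1+(1-e'^2)^{1/2}$ is an isometry in the unitization of $\mathcal D$, and $v^*c_2=0$. Hence $p=1-vv^*\in\mathcal D$ is large.

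Since $p$ is properly infinite, $p\mathcal Dp$ contains $\mathcal O_\infty$ unitally. A nonzero projection $q$ of class $0$ in $K_0(\mathcal O_\infty)$ is then large and satisfies $q\sim q\oplus q$. Any two projections with these two properties are properly infinite and full in the same ideal, and have class $0$ there. By Cuntz's theorem they are equivalent.

Both properties survive reindexing by any map $\nu\colon\mathbb N\to\mathbb N$ tending to infinity. Thus all reindexings of $q$ are equivalent.

*Passing to a homomorphism.* Represent $q$ by positive contractions $q_n$, and define
$$\pi_n\colon A_{\mathcal G}\to\mathbb K(H^\sharp\oplus H^\sharp),\qquad\pi_n(b)=q_n^\sharp bq_n^\sharp\oplus0.$$
These maps are equivariant, completely positive and contractive. By Lemma 1.2 they take compact values and are asymptotically multiplicative.

Suppose contractions $(w_n)$ implement an equivalence between the reindexings of $q$ by $\nu$ and $\mu$. Lemma 1.2(1) gives
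$$\|\operatorname{Ad}U(w_n^\sharp)(\pi_{\nu(n)}(b))-\pi_{\mu(n)}(b)\|\to0\qquad(b\in A_{\mathcal G}).$$
As $\nu$ and $\mu$ are arbitrary, the following holds. For every finite set and every tolerance, any two $\pi_m,\pi_n$ with large indices are conjugate by an invariant unitary, on that set and up to that tolerance. Choose a subsequence with summable tolerances and conjugate successively. The resulting maps converge pointwise to an equivariant $*$-homomorphism $\theta$.

Let $c$ witness that $q$ is large, with $c^*c=e$. Then $c_n^{\sharp*}q_n^\sharp bq_n^\sharp c_n^\sharp-e_n^\sharp b\to0$, and $e_n^\sharp\to1$ strictly. Hence $\|\theta(b)_x\|=\|b_x\|$ for every $x$. The essential submodule of $\theta$ is therefore a full proper correspondence from $A_{\mathcal G}$ to $B$. By Morita equivalence it comes from one from $A$ to $B$. ∎

### 2.2 Existence theorem

For the rest of Section 2, $A$ and $B$ are admissible. Let $\mathrm{Hom}_{\mathcal G}(A_{\mathcal G},B_{\mathcal G})$ be the set of nondegenerate equivariant $*$-homomorphisms. By Lemma 1.2(3), these represent exactly the full proper correspondences from $A_{\mathcal G}$ to $B$.

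We use two C\*-categories.

- **The category $\mathfrak Q$.** Its objects are the correspondences from $A_{\mathcal G}$ to $B$. Its morphisms are the invariant operators $T$ with $Tb-bT$ compact for all $b\in A_{\mathcal G}$, modulo those with $Tb$ compact for all $b$. A unitary in $\mathfrak Q$ is represented by a contractive cycle. By Lemma 1.2(2), every KK-class arises in this way.
- **The category $\mathfrak A$.** An object is a $\mathcal G$-Hilbert $B$-module with a family $(\pi_t)_{t\ge0}$ of equivariant representations of $A_{\mathcal G}$. Correspondences give constant families. Morphisms are the bounded, strictly continuous paths $(v_t)$ of invariant operators with $\|v_t\pi_t(b)-\pi'_t(b)v_t\|\to0$ for all $b$, modulo those with $\|v_t\pi_t(b)\|\to0$ for all $b$.

**Lemma 2.4.** *Let $H,E$ be correspondences from $A_{\mathcal G}$ to $B$, with $E$ full.*

1. *There is an isometry $H\to E^\infty$ in $\mathfrak Q$.*
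2. *If $H$ is proper, there is an isometry $H\to E$ in $\mathfrak A$.*

*Proof.* Write $H=H_0^\sharp$ and $E=E_0^\sharp$.

(1) Let $(e_n)$ be a good approximate unit of $\mathbb K(H_0)$, and put $k_n=(e_n-e_{n-1})^{1/2}$ with $e_0=0$. After passing to a subsequence of $(e_n)$, the series $\sum\|[k_n,a]\|$ and $\sum\|\partial k_n\|_K$ converge for all $K$ and all $a$ in a dense set.

Choose $c_n\in\mathbb K(H_0,E_0)$ by Corollary 2.2, with summable errors. Then $V\xi=(c_n\xi)_n$ is adjointable, and $V^*V-1$, $[V,a]$ and $\chi\,\partial V$ are compact. By Lemma 1.2(2), $V^\sharp$ is the required isometry.

(2) Let $(u_n)$ be a good approximate unit of $A$. It acts compactly on $H_0$. Corollary 2.2 gives contractions $c_n\colon H_0\to E_0$ with
$$c_n^*c_na\to a,\qquad[c_n,a]\to0,\qquad\|\partial c_n\|_K\to0.$$
Applied to the correspondences $A\oplus A$ and $A$, it also gives two sequences $x_n,x_n'\in A$ with these three properties and with $x_n^*x_n'\to0$. Pass to a subsequence so that $[x'_{n+1},x_n]\to0$.

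Then $z_n=x_nx'_{n+1}$ has the same three properties, and $z_n^*z_{n+1}\to0$. For $t\in[n,n+1]$ put
$$v_t=\cos\tfrac{\pi(t-n)}2\;z_nc_n+\sin\tfrac{\pi(t-n)}2\;z_{n+1}c_{n+1}.$$
By Lemma 1.2(1), $(v_t^\sharp)$ is the required isometry. ∎

From now on, $E$ is a fixed full proper correspondence from $A_{\mathcal G}$ to $B$ with a commuting invariant copy of $\mathcal O_2=C^*(o_1,o_2)$, as provided by Theorem 2.3. We call its representation $\theta$. Since $E\cong E\oplus E$, its KK-class is $0$.

**Lemma 2.5.** *For every object $H$ of $\mathfrak Q$ there is a unitary $u\colon H\oplus E^\infty\to E^\infty$ with $[u]=0$.*

*Proof.* Put $L=H^\infty$. Take the obvious unitaries $\sigma\colon L\oplus L\to L$ and $\sigma'\colon H\oplus L\to L$, and an isometry $V\colon L\to E^\infty$ in $\mathfrak Q$. Let $u'=W(V,\sigma)$. Then $u=u'(\sigma'\oplus1)(1\oplus u'^*)$ has class $[u']-[u']=0$. ∎

The next construction folds the infinite repeat $E^\infty$ into $E$. It is a variant of the existence argument in [Ga2].

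Let $T\colon(H,\pi)\to E^\infty$ be an invariant contraction which is unitary in $\mathfrak Q$. Put $\psi=\operatorname{Ad}U(T)\circ(\pi\oplus0)$. This is an equivariant representation on $E^\infty\oplus H$, and $\psi(b)-(\theta^\infty(b)\oplus0)$ is compact. Define
$$S\colon E^\infty\oplus H\to E\oplus H,\qquad S((\xi_i)_i,\eta)=\Big(\sum_io_2^{i-1}o_1\xi_i,\ \eta\Big).$$
This equivariant isometric module map intertwines $\theta^\infty\oplus0$ with $\theta\oplus0$. It need not be adjointable, but it induces a $*$-homomorphism $S_*$ on compact operators. Put
$$\varphi_T(b)=(\theta(b)\oplus0)+S_*\big(\psi(b)-(\theta^\infty(b)\oplus0)\big)\in\mathbb K(E\oplus H).$$
Since $(\theta(b)\oplus0)S_*(k)=S_*((\theta^\infty(b)\oplus0)k)$, the map $\varphi_T$ is an equivariant $*$-homomorphism. Let $M(T)$ be its essential submodule. This is a proper correspondence.

**Lemma 2.6.** $[M(T)]=[T]$.

*Proof.* Consider the module $\{\xi\in C([0,1],E\oplus H):\xi(0)\in\operatorname{ran}S\}$. The representations $\varphi_T$ and $\theta\oplus0$ both act on it, and they differ by compact operators of this module. So the identity operator is a cycle over $C([0,1],B)$.

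At $1$ its class is $[M(T)]-[E]=[M(T)]$. At $0$ it is unitarily equivalent to $U(T)\colon\pi\oplus0\to\theta^\infty\oplus0$. Up to a permitted perturbation, this is the sum of $T$ and a cycle with zero representations. ∎

**Theorem 2.7** (cf. [GS, Theorem 5.5]). *Every element of $KK^{\mathcal G}(A,B)$ is the class of some $\varphi\in\mathrm{Hom}_{\mathcal G}(A_{\mathcal G},B_{\mathcal G})$.*

*Proof.* Represent the element by a unitary $T\colon H^0\to H^1$ in $\mathfrak Q$. Let $u$ be given by Lemma 2.5 for $H^1$, and represent $T$ and $u$ by contractions. Then $M(u(T\oplus1))\oplus E$ is full and proper, and its class is $[T]$. ∎

### 2.3 Uniqueness theorem

A correspondence from $A_{\mathcal G}$ to $C([0,1],B)$ is the same as one from $C([0,1],A_{\mathcal G})$ to $C([0,1],B)$ for the groupoid $\mathcal G\times[0,1]$. So the preceding results apply to homotopies, with $C([0,1],E)$ in place of $E$.

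**Lemma 2.8** (cf. [Ph]). *Let $M$ be a proper correspondence from $A_{\mathcal G}$ to $C([0,1],B)$, with endpoints $M_0$ and $M_1$. Then $M_0\oplus E\cong M_1\oplus E$ in $\mathfrak A$.*

*Proof.* As $E\oplus E\cong E$, we may add $C([0,1],E)$ and assume that $M$ is full. Then $M$ is given by a point-norm continuous path $(\varphi_y)_{y\in[0,1]}$ in $\mathrm{Hom}_{\mathcal G}(A_{\mathcal G},B_{\mathcal G})$.

Lemma 2.4(2) gives invariant operators $V_{y,t}\colon B^\sharp\to E$, jointly strictly continuous in $(y,t)$. Uniformly in $y$, they satisfy
$$V_{y,t}\varphi_y(b)-\theta(b)V_{y,t}\to0,\qquad(V_{y,t}^*V_{y,t}-1)\varphi_y(b)\to0.$$

Put $y_k(t)=\min(1,k/(t+1))$. Let $L$ be the object $(B^\sharp)^\infty$ with the family of representations $\bigoplus_{k\ge1}\varphi_{y_k(t)}$. Then $V_t=\bigoplus_{k\ge1}V_{y_k(t),t}$ is an isometry $L\to E^\infty$ in $\mathfrak A$. By uniform continuity of $y\mapsto\varphi_y(b)$, the shift $\sigma\colon M_0\oplus L\to L$ is a unitary in $\mathfrak A$. We obtain a unitary
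$$W=W(V,\sigma)\colon M_0\oplus E^\infty\to E^\infty.$$
The same construction with all $y_k$ equal to $1$ gives a unitary $W'\colon M_1\oplus E^\infty\to E^\infty$. The operators $W_t$ and $W'_t$ agree on the $k$-th summand of $E^\infty$ whenever $k\ge t+1$.

Next we construct a continuous path of isometries $R_t\colon E\to E^\infty$, with entries in $\mathcal O_2$, whose range contains all summands with $k\le t+1$. Repeatedly splitting the last coordinate by $\xi\mapsto(o_1^*\xi,o_2^*\xi)$ gives unitaries $E\to E^n$ for all $n$. To join two consecutive ones, keep the first $n-1$ coordinates fixed and rotate the last one along
$$(\xi,0,0)\rightsquigarrow(0,0,\xi)\rightsquigarrow(o_1^*\xi,o_2^*\xi,0).$$
A suitable parametrization gives $R_t$.

Now $W$ and $W'$ agree on the projection $1-RR^*$. Hence the isometries $W(1\oplus R)$ and $W'(1\oplus R)$ have the same range projection. Their domains $M_0\oplus E$ and $M_1\oplus E$ are therefore isomorphic. ∎

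**Theorem 2.9** (cf. [GS, Theorem 5.7]). *Two maps $\varphi_0,\varphi_1\in\mathrm{Hom}_{\mathcal G}(A_{\mathcal G},B_{\mathcal G})$ have the same KK-class if and only if there is a strictly continuous path of invariant unitaries $w_t\in\mathcal M(B_{\mathcal G})$ with $w_0=1$ and $\operatorname{Ad}w_t\circ\varphi_0\to\varphi_1$ pointwise.*

*Proof.* Such a path gives a homotopy, so the condition is sufficient.

Conversely, suppose that the classes agree. By Lemma 1.2(2) there is an invariant contractive cycle $T\colon H^0\to H^1$ between correspondences over $C([0,1],B)$ such that, at the endpoints, $H^0_i=\varphi_i$ and $H^1_i=0$. Choose a contraction $u$ as in Lemma 2.5 for $H^1$. Put
$$M=M(u(T\oplus1)),\qquad N=M(u).$$
At the endpoint $i$, the operator $u(T\oplus1)$ is $(0,u_i)\colon\varphi_i\oplus E^\infty\to E^\infty$. Its dilation is the direct sum of $U(u_i)$ and $-1$ on $\varphi_i$. Hence $M_i\cong\varphi_i\oplus N_i$. Applying Lemma 2.8 to $M$ and to $N$ gives, in $\mathfrak A$,
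$$\varphi_0\oplus N_0\oplus E\cong\varphi_1\oplus N_1\oplus E\cong\varphi_1\oplus N_0\oplus E.$$

Consider the endomorphism algebra of $\varphi_0\oplus\varphi_1\oplus N_0\oplus E$ in $\mathfrak A$. The projections onto $\varphi_0$ and $\varphi_1$ have the same $K_0$-class. They are full and properly infinite by Lemma 2.4(2). By Cuntz's theorem there is a unitary $\varphi_0\to\varphi_1$ in $\mathfrak A$. Represent it by contractions $v_t$. Then
$$\operatorname{Ad}U(v_t)(\varphi_0(b)\oplus0)\to\varphi_1(b)\oplus0.$$

Identify the factor $\ell^2$ of $\mathcal H$ with $L^2[0,1]$. Rescaling onto $[0,\tau]$ and onto $[\tau,1]$ gives strictly continuous families of invariant isometries $j_\tau,j'_\tau$ with complementary ranges. As $\tau\to1$, we have $j_\tau\to1$ strictly. Choose $\tau(t)\to1$ and put $J_t=(j_{\tau(t)},j'_{\tau(t)})$. Then $J_t^*b'J_t\to b'\oplus0$ for $b'\in B_{\mathcal G}$. So $w_t=J_tU(v_t)J_t^*$ satisfies $\operatorname{Ad}w_t\circ\varphi_0\to\varphi_1$.

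Finally, $j_\tau w_0j_\tau^*+j'_\tau j_\tau'^*$ is a strictly continuous path of invariant unitaries from $1$ to $w_0$. We prepend it to the path. ∎

### 2.4 Classification and homotopy groups

**Proof of Theorem A.** By Theorem 2.7, choose $\varphi\colon A_{\mathcal G}\to B_{\mathcal G}$ and $\psi\colon B_{\mathcal G}\to A_{\mathcal G}$ with classes $\kappa$ and $\kappa^{-1}$. Theorem 2.9 gives paths of invariant unitaries with $\operatorname{Ad}u_t\circ\psi\varphi\to\mathrm{id}$ and $\operatorname{Ad}v_t\circ\varphi\psi\to\mathrm{id}$. We use a one-sided intertwining argument (cf. [Sz1]).

Put $z_t=v_t\varphi(u_t)^*$. For $a\in A_{\mathcal G}$ and $b\in B_{\mathcal G}$,
$$[z_t,\varphi(a)]\to0,\qquad z_t^*bz_t-\varphi(u_t\psi(b)u_t^*)\to0.$$
Consider the path $z_T^*z_t$ for $t\in[T,T']$, which starts at $1$. For large $T$, the whole path almost commutes with a given finite subset of $\varphi(A_{\mathcal G})$. For $T'$ then large enough, its endpoint conjugates a given finite subset of $B_{\mathcal G}$ almost into $\varphi(A_{\mathcal G})$.

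Fix dense sequences $(a_j)$ and $(b_j)$. Inductively choose such paths, with endpoints $z^{(n)}$, and elements $a_{j,n}$ as follows. Writing $Z_n=z^{(1)}\cdots z^{(n)}$, we require
$$\|Z_n^*b_jZ_n-\varphi(a_{j,n})\|\le2^{-n}\qquad(j\le n).$$
We also require the $n$-th path to commute up to $2^{-n}$ with $\varphi(a_j)$ and $\varphi(a_{j,m})$ for $j\le m<n$.

Along the concatenated path $Z_t$, the maps $\operatorname{Ad}Z_t\circ\varphi$ converge to an injective equivariant homomorphism $\varphi'$. It is surjective because $\|b_j-\varphi'(a_{j,n})\|\le2^{1-n}$. It is homotopic to $\varphi$. Thus $\kappa$ is the class of an equivariant isomorphism $A_{\mathcal G}\cong B_{\mathcal G}$, and so of an equivariant imprimitivity bimodule $M$ between $A$ and $B$.

If $A$ and $B$ are stable, then $M\cong M^\infty\cong B^\infty\cong B$ as Hilbert modules. In the unital case, $M\cong pB^n$ for a full projection $p$ with $pM_n(B)p\cong A$. So $p$ is properly infinite and $[p]_0=[1_B]_0$, and Cuntz's theorem gives $M\cong B$. In both cases $M$ is a cocycle conjugacy. ∎

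**Proof of Theorem B.** Here $\mathrm{Aut}_{\mathcal G}$ is the group of equivariant $C_0(X)$-linear automorphisms with the point-norm topology. A continuous map $Y\to\mathrm{Aut}_{\mathcal G}(A_{\mathcal G})$ is the same as an automorphism of $C(Y,A_{\mathcal G})$ that is equivariant for $\mathcal G\times Y$. Moreover,
$$KK^{\mathcal G\times Y}(C(Y,A),C(Y,A))=KK^{\mathcal G}(A,C(Y,A)),$$
since the two groups have the same nondegenerate cycles. By the proof of Theorem A, every unit of this ring comes from an automorphism. By Theorem 2.9, two automorphisms with the same class are homotopic through automorphisms. This proves the first assertion.

For $Y=S^n$, the kernel of evaluation at the base point is $I=KK^{\mathcal G}(A,S^nA)$. A product of two elements of $I$ factors through the restriction $C_0(\mathbb R^{2n},A)\to C_0(\mathbb R^n,A)$ to the diagonal, which is null-homotopic. Hence $I^2=0$, and $\pi_n\cong1+I\cong I$. ∎

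## 3 Dadarlat–Pennig theory for étale groupoids

In this section $\mathcal G$ is étale, so $X$ is open and closed in $\mathcal G$.

### 3.1 Outer actions

Let $A$ be a Kirchberg field with a $\mathcal G$-action. A *central isometry* is a sequence of contractions $v=(v_n)$ in $A$ with $v_n^*av_n\to a$ for all $a\in A$. Expanding $|av_n-v_na|^2$ shows that $[v_n,a]\to0$. We write
$$v\perp_Kw\quad\text{if}\quad\sup_{g\in K}\|v_n^*g(w_n)\|\to0.$$
Since $A$ is $\mathcal O_\infty$-stable, for every $m$ there are central isometries $\tau^1,\dots,\tau^m$ with $\tau_n^{i*}\tau_n^j=0$ for $i\neq j$.

Orthogonality relations can be accumulated by taking products. Let $(v^i)_{i\le m}$ and $(w^i)_{i\le m}$ be tuples of central isometries. Pass to a subsequence of the second tuple so that $w^i_n$ asymptotically commutes with the sections $g\mapsto v_n^{i*}g(v_n^j)$, uniformly on compact sets. Then the products $v^iw^i$ are central isometries, and
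$$v^iw^i\perp_Kv^jw^j\qquad\text{whenever }v^i\perp_Kv^j\text{ or }w^i\perp_Kw^j.\tag{3.1}$$

**Lemma 3.1.** *For every $K$ and $m$ there are central isometries $v^1,\dots,v^m$ with $v^i\perp_Kv^j$ for all $i\ne j$.*

*Proof.* By (3.1), it suffices to find one pair $v\perp_Kw$ when $K$ lies in an open bisection $\mathcal U$. Choose $\chi\in C_c(r(\mathcal U))$ with $0\le\chi\le1$ and $\chi=1$ on $r(K)$.

Take central isometries $w,w'$ with $w_n'^*w_n=0$. Define $z_n\in A$ by $z_n(r(g))=\chi(r(g))^{1/2}g(w'_n)$ for $g\in\mathcal U$. Then $z_n^*az_n\to\chi a$. Take another orthogonal pair $\tau^1,\tau^2$, so far along that $[\tau_n^1,z_n]\to0$. Then
$$v_n=\tau_n^1z_n+(1-\chi)^{1/2}\tau_n^2$$
is a central isometry. For $g\in K$ we have $v_n^*g(w_n)=z_n^*\tau_n^{1*}g(w_n)$, which is asymptotically equal to $\tau_n^{1*}g(w_n'^*w_n)=0$. ∎

**Proof of Theorem C.** Suppose that $A^\sharp\prec A$, and let $g\ne x$ be an arrow from $x$ to $x$. Imitating vectors supported on $X$ gives contractions $v_n\in A_x$ with $v_n^*av_n\to a$ and $v_n^*a\,g(v_n)\to0$ for all $a\in A_x$. If $g$ acted by $\operatorname{Ad}u$, then $v_n^*a\,g(v_n)=v_n^*(au)v_nu^*$ would tend to $a$. So the action is outer.

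Conversely, assume that the action is outer. Fix a finite set $F\subset A$, a compact set $K\subset\mathcal G\setminus X$ and $\varepsilon>0$.

*Local solutions.* Let $x\in X$. Outer actions of countable groups on Kirchberg algebras are isometrically shift-absorbing [GS, Theorem 3.15]. Apply this to the isotropy group at $x$ and lift to $A$. We obtain a contraction $b\in A$ such that
$$\|(b^*ab-a)_x\|<\varepsilon\quad(a\in F),\qquad\|b^*g(b)\|<\varepsilon\quad(g\in K,\ r(g)=s(g)=x).$$
The set $\{g\in K:\|b^*g(b)\|\ge\varepsilon\}$ is compact. So $x$ has a neighbourhood on which the first inequality holds, and such that the second holds for all $g\in K$ with both ends in it.

*Gluing.* Choose a compact set $C\subset X$ outside which all $a\in F$ have norm less than $\varepsilon$. Cover $C$ by finitely many such neighbourhoods, with elements $b_1,\dots,b_m$. Take subordinate functions $\chi_i\in C_c(X)_+$ with $\sum\chi_i\le1$ and equality on $C$. Apply Lemma 3.1 to $K\cup\bigcup\operatorname{supp}\chi_i$, and put
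$$w_n=\sum_i\chi_i^{1/2}v_n^ib_i.$$
In the products $w_n^*w_n$, $w_n^*aw_n$ and $w_n^*g(w_n)$, the terms with $i\ne j$ tend to $0$. Hence $\limsup\|w_n\|\le1$, and $w_n^*aw_n\to\sum\chi_ib_i^*ab_i$. This limit is within $2\varepsilon$ of $a$ for $a\in F$. Moreover, uniformly for $g\in K$,
$$\|w_n^*g(w_n)\|\le\sum_i\chi_i(r(g))^{1/2}\chi_i(s(g))^{1/2}\|b_i^*g(b_i)\|+o(1)\le\varepsilon+o(1).$$

A diagonal argument now gives a central isometry $w$ with $w\perp_Kw$ for all compact $K\subset\mathcal G\setminus X$. Multiplying by $\tau^1,\dots,\tau^m$ as in (3.1), we obtain for each $m$ central isometries $w^1,\dots,w^m$ such that $w^i\perp_Kw^j$ whenever $i\neq j$ or $K\cap X=\emptyset$.

*Conclusion.* Let $\xi=(\xi^1,\dots,\xi^m,0,\dots)\in A^\sharp$ be compactly supported. Define $\eta_n\in A$ by
$$\eta_n(x)=\sum_i\sum_{r(h)=x}h(w_n^i)\,\xi^i(h).$$
For two such vectors $\xi,\xi'$, the coefficient $\eta_n^*a\,g(\eta'_n)$ is a sum of a bounded number of terms, indexed by $i,j,h,h'$. Only those with $i=j$ and $h=gh'$ survive in the limit. So it converges to $\langle\xi,a\,g\xi'\rangle$, uniformly on $K\cup X$, for every $K$ and every $a\in A\cup\{1\}$. Thus $A^\sharp\prec A$. ∎

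### 3.2 The range of the invariant

Nontrivial quasi-free automorphisms of $\mathcal O_\infty$ are outer [GS, Proposition 3.2]. So the action on $\mathcal O_{\mathcal G}$ from Example 1.5 is outer, and hence isometrically shift-absorbing by Theorem C.

**Proposition 3.2** (cf. [Ku, D2, Me2]). *Every nuclear $\mathcal G$-algebra $C$ that is continuous over $X$ is $KK^{\mathcal G}$-equivalent to a stable Kirchberg field with an outer action.*

*Proof.* We first make the fibres unital. Let $Q$ be a corner of $\mathcal O_\infty$ containing $\mathcal O_2$ unitally. Let $C^+=C+C_0(X)$ be the fibrewise unitization, and put
$$C'=C\otimes Q+C_0(X)\otimes\mathcal O_2\subset C^+\otimes Q.$$
This is a nuclear continuous field with unital fibres. It is an equivariantly split extension of $C_0(X)\otimes\mathcal O_2$ by $C\otimes Q$. So it is $KK^{\mathcal G}$-equivalent to $C$.

By [Bl, Théorème 3.3], $C'$ has a fibrewise faithful representation on a Hilbert $C_0(X)$-module. Take its essential part, induce it, and form the infinite repeat $L$. Let $\mathcal T$ be the Toeplitz–Pimsner algebra of $L\otimes_XC'$, where $C'$ acts on the left through $L$.

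By the universal property, the fibres of $\mathcal T$ are the Toeplitz–Pimsner algebras of $L_x\otimes C'_x$. These are Kirchberg algebras by Kumjian's theorem [Ku]. The Fock representation is fibrewise faithful on a continuous field of Hilbert modules, so $\mathcal T$ is continuous.

The inclusion $C'\to\mathcal T$ is a KK-equivalence [Pi, Theorem 4.4]. Pimsner's inverse and his homotopy are built functorially from the correspondence, so they are $C_0(X)$-linear and equivariant. Hence the inclusion is a $KK^{\mathcal G}$-equivalence. For the same reason, so is $C_0(X)\to\mathcal O_{\mathcal G}$.

Thus $\mathcal T\otimes_X\mathcal O_{\mathcal G}\otimes\mathbb K$ is a stable Kirchberg field that is $KK^{\mathcal G}$-equivalent to $C$. Its action is isometrically shift-absorbing, and hence outer. ∎

### 3.3 Classification by bundles over $B\mathcal G$

Assume now that $\mathcal G$ is amenable and has torsion-free isotropy groups. Let $p\colon Z\to X$ be a universal proper $\mathcal G$-space, chosen second countable and locally compact [Tu1, Section 6]. Every second countable, locally compact proper $\mathcal G$-space maps equivariantly to $Z$, uniquely up to equivariant homotopy. Applied to $\mathcal G$ itself, this shows that $p$ has a continuous section.

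The action on $Z$ is free, and we put $B\mathcal G=Z/\mathcal G$. The quotient map is a local homeomorphism. Pulling back along it identifies fields and imprimitivity bimodules over $B\mathcal G$ with equivariant ones over $Z$. If $A$ is locally trivial with fibre $\mathsf A$, then so is its *Borel construction* $p^*A/\mathcal G$. Let $\delta(A)\in[B\mathcal G,B\mathrm{Aut}(\mathsf A)]$ be the class of this bundle.

We use Tu's theorem in the following form.

**Theorem 3.3** ([Tu2, Théorème 9.3]; see also [PY]). *There are a proper $\mathcal G$-space $Z_0$ with open anchor map, and a $\mathcal G\ltimes Z_0$-algebra $P$ which is a continuous field of nuclear C\*-algebras over $Z_0$, such that $P$ is $KK^{\mathcal G}$-equivalent to $C_0(X)$.*

Fix an equivariant map $f\colon Z_0\to Z$.

**Proof of Theorem D.** A separable purely infinite algebra with no unital quotient is stable [KR1, Theorem 4.24]. So all Kirchberg fields with fibre $\mathsf A$ are stable, and two such fields that are Morita equivalent over their base are isomorphic over it. A cocycle conjugacy descends to a Morita equivalence over $B\mathcal G$. Hence $\delta$ is well defined on cocycle conjugacy classes.

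*Injectivity.* If $\delta(A)=\delta(B)$, then $p^*A\cong p^*B$ equivariantly. Pulling back along $f$ and tensoring with $P$ gives $P\otimes_XA\cong P\otimes_XB$. So $A$ and $B$ are $KK^{\mathcal G}$-equivalent. By Theorems C and A they are cocycle conjugate.

*Surjectivity.* Let $C$ be the pullback to $Z$ of a given $\mathsf A$-bundle over $B\mathcal G$. The $\mathcal G$-algebra $C'=P\otimes_{Z_0}f^*C$ is nuclear. It is continuous over $X$ because the anchor map of $Z_0$ is open. By Proposition 3.2, it is $KK^{\mathcal G}$-equivalent to a stable Kirchberg field $A$ with an outer action.

The two maps $\mathrm{pr}_1$ and $f\circ\mathrm{pr}_2$ from $Z\times_XZ_0$ to $Z$ are equivariantly homotopic. By homotopy invariance of bundles over the orbit space, the two pullbacks of $C$ are equivariantly isomorphic. Therefore
$$p^*C'\cong C\otimes_Zp^*P$$
as $\mathcal G\ltimes Z$-algebras. The right-hand side is $KK^{\mathcal G\ltimes Z}$-equivalent to $C$. Hence so is $p^*A$.

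The groupoid $\mathcal G\ltimes Z$ is amenable, étale and principal, so its actions on Kirchberg fields are all admissible. By Theorem A, $p^*A$ and $C$ are equivariantly Morita equivalent. Restricting along a section of $p$ shows that $A$ is locally trivial with fibre $\mathsf A$. Descending to $B\mathcal G$ shows that $\delta(A)$ is the given class.

For $\mathsf A=D\otimes\mathbb K$, the target of $\delta$ is $E^1_D(B\mathcal G)$ by [DP]. ∎

The following corollary is an analogue of the uniqueness theorem in [PSV].

**Corollary 3.4.** *Let $\mathcal G$ be as in Theorem D, with $X$ compact, and let $D$ be a strongly self-absorbing Kirchberg algebra. Up to cocycle conjugacy, there is exactly one outer action of $\mathcal G$ on the field $C(X)\otimes D$. If $\mathcal G$ is principal, every action on this field is cocycle conjugate to the trivial one.*

*Proof.* The field $\mathcal O_{\mathcal G}\otimes D$ gives an outer action. Let $A$ and $B$ be two such actions. Since $\mathrm{Aut}(D)$ is contractible [DP], their Borel constructions are trivial. So the pullback to $Z$ of the unital inclusion $A\to A\otimes_XB$ is equivariantly isomorphic to
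$$C_0(Z)\otimes D\to C_0(Z)\otimes D\otimes D,\qquad c\mapsto c\otimes1.$$
The first factor embedding $D\to D\otimes D$ is a KK-equivalence [DW]. Tensoring with $P$ shows that $A\to A\otimes_XB$ is a $KK^{\mathcal G}$-equivalence. The same holds for $B\to A\otimes_XB$. Both maps are unital, so Theorem A applies. For a principal groupoid, every action is outer. ∎

**Example 3.5.** Let $M$ be a closed foliated manifold whose holonomy groupoid is Hausdorff and amenable, and whose holonomy coverings are contractible. Let $\mathcal G$ be the restriction of this groupoid to a complete transversal. Its isotropy groups are torsion-free, and $M$ is a model for $B\mathcal G$. By Theorem D, the outer actions of $\mathcal G$ on locally trivial $D\otimes\mathbb K$-bundles are classified by $E^1_D(M)$.

## References

[AR] C. Anantharaman-Delaroche and J. Renault, *Amenable groupoids*, Monogr. Enseign. Math. 36 (2000).

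[BC] B. Blackadar and J. Cuntz, The structure of stable algebraically simple C\*-algebras, Amer. J. Math. 104 (1982).

[BF] S. Bhattacharjee and M. Forough, Equivariant extensions and Kasparov theory, arXiv:2612.01892.

[Bl] É. Blanchard, Déformations de C\*-algèbres de Hopf, Bull. Soc. Math. France 124 (1996).

[Cu] J. Cuntz, K-theory for certain C\*-algebras, Ann. of Math. 113 (1981).

[D1] M. Dadarlat, The homotopy groups of the automorphism group of Kirchberg algebras, J. Noncommut. Geom. 1 (2007).

[D2] M. Dadarlat, Fiberwise KK-equivalence of continuous fields of C\*-algebras, J. K-Theory 3 (2009).

[DP] M. Dadarlat and U. Pennig, A Dixmier–Douady theory for strongly self-absorbing C\*-algebras, J. Reine Angew. Math. 718 (2016).

[DW] M. Dadarlat and W. Winter, On the KK-theory of strongly self-absorbing C\*-algebras, Math. Scand. 104 (2009).

[EP] D. E. Evans and U. Pennig, Equivariant higher Dixmier–Douady theory for circle actions on UHF-algebras, arXiv:2201.13364.

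[Ga1] J. Gabe, A new proof of Kirchberg's $\mathcal O_2$-stable classification, J. Reine Angew. Math. 761 (2020).

[Ga2] J. Gabe, Classification of $\mathcal O_\infty$-stable C\*-algebras, Mem. Amer. Math. Soc. 293 (2024).

[GS] J. Gabe and G. Szabó, The dynamical Kirchberg–Phillips theorem, Acta Math. 232 (2024).

[HRW] I. Hirshberg, M. Rørdam and W. Winter, $C_0(X)$-algebras, stability and strongly self-absorbing C\*-algebras, Math. Ann. 339 (2007).

[Iz] M. Izumi, Group actions on operator algebras, Proc. ICM 2010, Vol. III.

[Ka] H. Kamikawa, The homotopy groups of the equivariant automorphism group of Kirchberg algebras with compact group actions and equivariant Dadarlat–Pennig theory, arXiv:2606.09212.

[Ki] E. Kirchberg, Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren, in *C\*-algebras (Münster, 1999)*, Springer (2000).

[KR1] E. Kirchberg and M. Rørdam, Non-simple purely infinite C\*-algebras, Amer. J. Math. 122 (2000).

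[KR2] E. Kirchberg and M. Rørdam, Purely infinite C\*-algebras: ideal-preserving zero homotopies, Geom. Funct. Anal. 15 (2005).

[Ku] A. Kumjian, On certain Cuntz–Pimsner algebras, Pacific J. Math. 217 (2004).

[LG] P.-Y. Le Gall, Théorie de Kasparov équivariante et groupoïdes I, K-Theory 16 (1999).

[Me1] R. Meyer, Equivariant Kasparov theory and generalized homomorphisms, K-Theory 21 (2000).

[Me2] R. Meyer, On the classification of group actions on C\*-algebras up to equivariant KK-equivalence, Ann. K-Theory 6 (2021).

[MP] J. A. Mingo and W. J. Phillips, Equivariant triviality theorems for Hilbert C\*-modules, Proc. Amer. Math. Soc. 91 (1984).

[Ph] N. C. Phillips, A classification theorem for nuclear purely infinite simple C\*-algebras, Doc. Math. 5 (2000).

[Pi] M. Pimsner, A class of C\*-algebras generalizing both Cuntz–Krieger algebras and crossed products by $\mathbb Z$, Fields Inst. Commun. 12 (1997).

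[PS] M. Pagliero and G. Szabó, Classification of equivariantly $\mathcal O_2$-stable amenable actions on nuclear C\*-algebras, arXiv:2309.12472.

[PSV] S. Popa, D. Shlyakhtenko and S. Vaes, Classification of regular subalgebras of the hyperfinite $\mathrm{II}_1$ factor, J. Math. Pures Appl. 140 (2020).

[PY] V. Proietti and M. Yamashita, Homology and K-theory of dynamical systems I. Torsion-free ample groupoids, Ergodic Theory Dynam. Systems 42 (2022).

[Sz1] G. Szabó, On a categorical framework for classifying C\*-dynamics up to cocycle conjugacy, J. Funct. Anal. 280 (2021).

[Sz2] G. Szabó, The uniqueness theorem for Kasparov theory, arXiv:2601.23029.

[Tu1] J.-L. Tu, La conjecture de Novikov pour les feuilletages hyperboliques, K-Theory 16 (1999).

[Tu2] J.-L. Tu, La conjecture de Baum–Connes pour les feuilletages moyennables, K-Theory 17 (1999).

[TW] A. S. Toms and W. Winter, Strongly self-absorbing C\*-algebras, Trans. Amer. Math. Soc. 359 (2007).
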